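\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pfstep}[1]{\par\vspace{.5em}\noindent{\it #1.}}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\mathrm d}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\ub}{\underline u}
\newcommand{\nub}{\underline\nu}
\newcommand{\cK}{\mathcal K}
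\newcommand{\mm}{\mathfrak m}

\begin{document}

\title[High-frequency limits and Burnett's conjecture]{High-frequency limits without a gauge condition\\ and Burnett's conjecture in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g_n$ be solutions to the Einstein vacuum equations which converge locally uniformly to a Lorentzian metric $g$. Suppose that their first derivatives are locally bounded in $L^q$ for some $q>3$. We prove that $g$ solves the Einstein--massless Vlasov system. We need \emph{no symmetry, no gauge condition, no rate of convergence and no bound on second derivatives}. The case $q=\infty$ proves Burnett's conjecture.

The conclusion persists for $q=3$ if the metrics are uniformly H\"older continuous. For sequences bounded only in $C^\alpha\cap W^{1,2}$, we show that the Ricci tensor of the limit still has the massless Vlasov form, and we give a criterion for the limit to consist of two measure-valued null dusts.
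\end{abstract}

\maketitle

\section{Introduction}

A weak limit of vacuum spacetimes may contain matter. Luk and Rodnianski \cite{LR} identified this matter for angularly regular spacetimes in a double null gauge: it consists of two null dusts. This paper identifies it when no direction and no gauge is preferred.

We recall the problem in \textbf{Section~\ref{sec:problem}} and describe the results in \textbf{Section~\ref{sec:results}}. Earlier work is discussed in \textbf{Section~\ref{sec:related}}, and the method in \textbf{Section~\ref{sec:ideas}}.

\subsection{The problem}\label{sec:problem}

\begin{conjecture}[Burnett \cite{Burnett}]\label{conj}
Let $g_n$ be vacuum metrics which converge locally uniformly to a Lorentzian metric $g$, with $\rd g_n$ locally uniformly bounded. Then $g$, together with a suitable measure-valued Vlasov field, solves the Einstein--massless Vlasov system.
\end{conjecture}

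The conjecture is often stated, as in \cite{LR}, under the stronger hypothesis
\begin{equation}\label{eq:scale}
|g_n-g|\le\lambda_n,\qquad |\rd g_n|\le C,\qquad |\rd^2g_n|\le C\lambda_n^{-1},\qquad\lambda_n\to0,
\end{equation}
which confines the oscillations to frequencies of order $\lambda_n^{-1}$. To our knowledge, even this version has been proved only under gauge conditions.

\subsection{Main results}\label{sec:results}

\begin{theorem}\label{thm:intro}
Let $g_n$ be vacuum metrics on a manifold of dimension $d\ge3$ which converge locally uniformly to a Lorentzian metric $g$. If $g_n$ is bounded in $W^{1,q}_{loc}$ for some $q>3$, then $g$ solves the Einstein--massless Vlasov system. In particular, Conjecture~\ref{conj} is true.
\end{theorem}

The $g_n$ may be weak solutions and may oscillate on arbitrarily many scales. No further regularity of $g$ is assumed. The precise statements, Theorems~\ref{thm:main} and \ref{thm:dust}, go further in three ways.
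\begin{enumerate}
\item The endpoint $q=3$ is allowed if $|\rd g_n|^3$ is uniformly integrable, or if $g_n$ is bounded in $C^\alpha$ for some $\alpha>0$.
\item For sequences bounded in $C^\alpha\cap W^{1,2}$, which include those of \cite{LR}, $\Ric(g)$ is the second moment of a non-negative measure on the null cone.
\item In the class of (2), the null dust equations of \cite{LR} follow from $L^2$ compactness of a single angular derivative, provided that the limit metric is in $W^{1,3}$.
\end{enumerate}

The exponent $3$ has a simple meaning. If $\rd g_n$ is bounded in $L^q$, then the force in the Vlasov equation is in $L^q$ and the density is in $L^{q/2}$. H\"older's inequality defines their product exactly when $q\ge3$.

We do not decide whether the Vlasov equation holds for $q<3$ (say, for smooth limits), or for $q=3$ without either condition in (1). Thus our results do not contain the compactness theorem of \cite{LR}, which treats limits that are only $W^{1,2}$ by using angular regularity. We also do not address the converse of Conjecture~\ref{conj}.

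\subsection{Related works}\label{sec:related}

\subsubsection{Burnett's conjecture in a fixed gauge}
Huneau and Luk \cite{HL.U1} proved the conjecture under $\mathbb U(1)$ symmetry in an elliptic gauge, assuming \eqref{eq:scale} and similar bounds on higher derivatives. Guerra and Teixeira da Costa \cite{GT} weakened the hypotheses in that setting, keeping a condition on second derivatives.

The closest result to ours is due to Huneau and Luk \cite{HL.wave}. It needs no symmetry. It assumes a smooth limit, the bounds \eqref{eq:scale}, and a generalized wave coordinate condition: the contracted Christoffel symbols converge at a power rate in $\lambda_n$ and have bounded first derivatives. Removing the bound on $\rd^2g_n$, even in that gauge, is posed there as an open problem. Theorem~\ref{thm:intro} removes both this bound and the gauge condition.

\subsubsection{Results without a gauge condition}
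Green and Wald \cite{GW} showed that, under Burnett's hypotheses, the effective stress-energy tensor is trace-free and obeys the weak energy condition. Mondino, Ryborz and S\"amann \cite{MRS} obtained the strong energy condition for smooth $C^0$ limits of uniformly globally hyperbolic vacuum metrics. Neither result gives a kinetic equation.

\subsubsection{The converse problem}
Vacuum approximations of given solutions with matter are constructed in \cite{HL.HF,LR,Touati,HL.Vlasov}. See the survey \cite{HL.survey} for more.

\subsection{Brief discussion of the proof}\label{sec:ideas}
Following Huneau and Luk, we take the Vlasov field to be a contraction of the microlocal defect measure of $h_n=g_n-g$. On the null cone, our formula for it and the proof of its positivity are those of \cite{HL.wave}. The difficulty is the transport equation.

We test the first variation of the Einstein--Hilbert action against a localized version of $ia(D)g_n$, where $a$ is odd and homogeneous of degree one. The error in the Vlasov equation is then a single cubic expression in $h_n$, with symbol
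\[
\big(a(\xi_1)+a(\xi_2)+a(\xi_3)\big)\,V,\qquad \xi_1+\xi_2+\xi_3=0,
\]
where $V$ is the cubic part of the action. Three facts show that it tends to zero.
\begin{enumerate}
\item A Fourier multiplier $\Pi(D)$, independent of the metric, removes the pure gauge part of $h_n$. What remains obeys a scalar wave equation on $g_n$. Diffeomorphism invariance lets us insert $\Pi$ in all three arguments of $V$. This replaces the choice of a gauge.
\item The factor $\sum a(\xi_j)$ vanishes on collinear frequencies, so nearly collinear interactions are small.
\item Three null covectors which sum to zero are collinear. This handles the remaining interactions of comparable frequencies. For $|\xi_1|\ll|\xi_2|$ we use that the stress-energy tensor of the two fast waves has bounded divergence, so that it cannot correlate with a slow wave travelling in another direction. This replaces the bound on second derivatives.
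\end{enumerate}

Several ingredients have been used on this problem before. Calder\'on commutators appear in \cite{HL.U1}. Parity and Lagrangian structure are exploited in \cite{GT}. A splitting according to the angle between frequencies, taken from Ionescu and Pausader \cite{IP}, is used in \cite{HL.wave}.

\subsection{Outline of the paper}
\textbf{Section~\ref{sec:geo}} contains the definitions and the algebra, and \textbf{Section~\ref{sec:main}} the precise theorems. \textbf{Section~\ref{sec:mult}} proves the multiplier estimates. We construct the Vlasov field in \textbf{Section~\ref{sec:measure}}, isolate the cubic term in \textbf{Section~\ref{sec:reduction}}, and show that it vanishes in \textbf{Section~\ref{sec:cubic}}. \textbf{Section~\ref{sec:dust}} returns to null dust.

\section{Geometric preliminaries}\label{sec:geo}

\subsection{Weak solutions}
Let $\mathcal M$ be a smooth manifold of dimension $d\ge3$. All metrics have signature $(-,+,\dots,+)$ and belong to $C^0\cap W^{1,2}_{loc}$. In coordinates, $\Ric(g)$ is the sum of an $L^1_{loc}$ function and first derivatives of $L^2_{loc}$ functions. It can therefore be paired with compactly supported tensors of class $C^0\cap W^{1,2}$. The pairing is continuous when the metric and the tensor converge strongly in that class. We call $g$ \textbf{vacuum} if $\Ric(g)=0$ in this sense.

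By a \textbf{measure on $S^*\mathcal M$} we mean a positive linear functional on the continuous functions on $T^*\mathcal M\setminus0$ which are compactly supported in $x$ and positively homogeneous of degree $2$ in $\xi$. Over a chart $U$ it is a non-negative Radon measure on $U\times\Sp$. Put $p(x,\xi)=g^{\alpha\beta}(x)\xi_\alpha\xi_\beta$. The following is the formulation of \cite{HL.U1,HL.wave}.

\begin{definition}\label{def:EV}
A metric $g$ and a measure $\mu$ on $S^*\mathcal M$ solve the \textbf{Einstein--massless Vlasov system} if the following hold.
\begin{enumerate}
\item[(V1)] $\mu$ is supported in $\{p=0\}$.
\item[(V2)] $\int\Ric(g)(X,Y)\,\mathrm{dVol}_g=\int\xi(X)\xi(Y)\,\ud\mu$ for all vector fields $X,Y\in C^\infty_c$.
\item[(V3)] For every smooth $b(x,\xi)$, compactly supported in $x$ and positively homogeneous of degree $1$ in $\xi$,
\[
\int\{p,b\}\,\ud\mu=0,\qquad\{p,b\}=\rd_{\xi_\alpha}p\,\rd_{x^\alpha}b-\rd_{x^\alpha}p\,\rd_{\xi_\alpha}b.
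\]
\end{enumerate}
\end{definition}

Whenever we assert (V3), $g$ is in $W^{1,3}_{loc}$ and the projection of $\mu$ to each chart has a density in $L^{3/2}_{loc}$. The integral then converges absolutely.

\subsection{The linearized Ricci operator}
Let $\Sym$ be the space of symmetric covariant $2$-tensors on $\R^d$, with components labelled by $I,J,K$. Multilinear maps are extended complex linearly. For a Lorentzian $\gamma\in\Sym$, covectors $\xi,X,Y$ and $u,v\in\Sym$, set
\begin{gather*}
(X|Y)=\gamma^{\alpha\beta}X_\alpha Y_\beta,\qquad p(\xi)=(\xi|\xi),\qquad\xi\odot X=\xi\otimes X+X\otimes\xi,\qquad uX=u(X^\sharp,\cdot),\\
\langle u,v\rangle=u^{\alpha\beta}v_{\alpha\beta}-\tfrac12\tr u\tr v,\qquad H(\xi)u=u\xi-\tfrac12(\tr u)\xi,\qquad E(\xi)u=p(\xi)u-\xi\odot H(\xi)u.
\end{gather*}
Indices are raised with $\gamma$, which we show as a subscript when needed, and $|\gamma|=|\det\gamma|$. Otherwise dots and absolute values are Euclidean.

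For $\xi\ne0$, let $\Pi(\xi)$ be the Euclidean orthogonal projection of $\Sym$ with kernel $\{\xi\odot X\}$. Since $X\mapsto\xi\odot X$ is injective, $\Pi$ is smooth and homogeneous of degree zero. It does not depend on $\gamma$.

For a variable metric $\gamma$, define $P_\gamma=\rd_\alpha\gamma^{\alpha\beta}\rd_\beta$ and
\[
L_\gamma u=P_\gamma u-\rd\odot\big(H_\gamma(\rd)u\big)=:\rd_\alpha(L^{\alpha\beta}_\gamma\rd_\beta u),\qquad\text{so that }L_\gamma^{\alpha\beta}\xi_\alpha\xi_\beta=E_\gamma(\xi).
\]
The coordinate formula for the Ricci tensor reads
\begin{equation}\label{eq:Ric}
-2\Ric(\gamma)=L_\gamma\gamma+(\text{a quadratic form in $\rd\gamma$, with coefficients smooth in $\gamma$}).
\end{equation}

\begin{lemma}\label{lem:alg}
Let $\xi\neq0$. Then
\begin{gather}
\langle Eu,v\rangle=p\langle u,v\rangle-2(Hu|Hv),\label{eq:Esym}\\
E\Pi=E,\qquad p\Pi=\Pi E,\qquad\xi\odot H\Pi u=(\Pi-1)Eu.\label{eq:Pi}
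\end{gather}
If $p(\xi)\ne0$, then $\ker E=\ker\Pi$. If $p(\xi)=0$, then $\ker E=\ker H$, and $\langle u,\bar u\rangle\ge0$ on this space.
\end{lemma}
\begin{proof}
One computes $\langle\xi\odot X,v\rangle=2(X|Hv)$ and $H(\xi\odot X)=pX$. The first identity gives \eqref{eq:Esym}. The second gives $E(\xi\odot X)=0$, that is, $E\Pi=E$. Applying $\Pi$ to the definition of $E$ gives $\Pi E=p\Pi$. Hence $\xi\odot H\Pi u=p\Pi u-E\Pi u=(\Pi-1)Eu$. The descriptions of the kernel follow.

Suppose $p=0$ and $Hu=0$. Complete $L=\xi^\sharp$ to a null frame $(L,\underline L,e_A)$ with $\gamma(L,\underline L)=-1$. Then $u_{LL}=u_{LA}=0$ and $\tr u=-2u_{L\underline L}$. Therefore $\langle u,\bar u\rangle=\sum_{A,B}|u_{AB}|^2$.
\end{proof}

\subsection{The variational structure}
Up to a divergence, the Einstein--Hilbert Lagrangian equals
\[
\sqrt{|\gamma|}\,\gamma^{\kappa\lambda}\big(\Gamma^\alpha_{\kappa\beta}\Gamma^\beta_{\lambda\alpha}-\Gamma^\alpha_{\kappa\lambda}\Gamma^\beta_{\alpha\beta}\big)=:-\tfrac12M_\gamma\rd\gamma\cdot\rd\gamma;
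\]
see \cite[\S93]{LL}. Here $M_\gamma$ is a symmetric matrix acting on $\R^d\otimes\Sym$, smooth in $\gamma$. Write $M'_\gamma[k]$ for its derivative in the direction $k\in\Sym$, and $G$ for the Einstein tensor. For compactly supported $k$, the first variation formula is
\begin{equation}\label{eq:var}
\int G^{\alpha\beta}(\gamma)k_{\alpha\beta}\sqrt{|\gamma|}\,\ud x=\int\Big(M_\gamma\rd\gamma\cdot\rd k+\tfrac12M'_\gamma[k]\rd\gamma\cdot\rd\gamma\Big)\ud x.
\end{equation}
By mollification it holds for $\gamma,k\in C^0\cap W^{1,2}_{loc}$. Linearizing at a constant metric and using \eqref{eq:Ric}, we get
\begin{equation}\label{eq:Q}
Q_\gamma(\xi)(u,v):=M_\gamma(\xi\otimes u)\cdot(\xi\otimes v)=\tfrac12\sqrt{|\gamma|}\,\langle E(\xi)u,v\rangle.
\end{equation}

\begin{lemma}\label{lem:dQ}
Let $\mathfrak d$ be any directional derivative in the variables $(\gamma,\xi)$. For $u,v\in\ker E_\gamma(\xi)$,
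\[
(\mathfrak dQ)(u,v)=\tfrac12\sqrt{|\gamma|}\,\mathbf 1_{\{p=0\}}\langle u,v\rangle\,\mathfrak dp.
\]
\end{lemma}
\begin{proof}
If $p=0$, differentiate \eqref{eq:Q} using \eqref{eq:Esym} and $Hu=Hv=0$. If $p\ne0$, then $u=\xi\odot X$. Differentiating the identity $Q_\gamma(\xi)(\xi\odot X,v)=0$ gives $(\mathfrak dQ)(u,v)=-Q(\mathfrak d\xi\odot X,v)$. This vanishes because $Ev=0$.
\end{proof}

For a constant metric $\eta$ and $\xi_1+\xi_2+\xi_3=0$, define
\[
V(u_1,u_2,u_3)=\sum_{\text{cyclic}}M'_\eta[u_1](\xi_2\otimes u_2)\cdot(\xi_3\otimes u_3).
\]
This is symmetric under permutations of the pairs $(\xi_j,u_j)$. The next lemma is the classical Ward identity for the three-graviton vertex.

\begin{lemma}\label{lem:Ward}
With all operations taken with respect to $\eta$,
\begin{equation}\label{eq:Ward}
\begin{split}
V(\xi_1\odot X,u_2,u_3)={}&Q(\xi_2)\big(u_2,\,(X|\xi_3)u_3+\xi_1\odot u_3X\big)\\
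&+Q(\xi_3)\big(u_3,\,(X|\xi_2)u_2+\xi_1\odot u_2X\big).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ be a symmetric tensor and $Z$ a vector field, both in $C_c^\infty$. By the contracted Bianchi identity, \eqref{eq:var} vanishes for $\gamma=\eta+tw$ and $k=\mathcal L_Z\gamma$. Put $k_0=\mathcal L_Z\eta$. Taking the coefficient of $t^2$ and polarizing in $w$ gives
\begin{multline*}
\int M'_\eta[k_0]\rd w\cdot\rd w'+M'_\eta[w]\rd w'\cdot\rd k_0+M'_\eta[w']\rd k_0\cdot\rd w\\
=-\int\big(M_\eta\rd w\cdot\rd\mathcal L_Zw'+M_\eta\rd w'\cdot\rd\mathcal L_Zw\big).
\end{multline*}
Compare symbols, with $(Z,w,w')$ corresponding to $(X^\sharp e^{ix\cdot\xi_1},u_2e^{ix\cdot\xi_2},u_3e^{ix\cdot\xi_3})$. The amplitudes of $k_0$ and $\mathcal L_Zw'$ are $i\xi_1\odot X$ and $i((X|\xi_3)u_3+\xi_1\odot u_3X)$. The result is \eqref{eq:Ward} multiplied by $-i$.
\end{proof}

\section{Main results}\label{sec:main}

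\begin{definition}
Let $q\in\{2,3\}$. A sequence of vacuum metrics $g_n$ satisfies $(\mathrm H_q)$ if it converges locally uniformly to a Lorentzian metric $g$, is bounded in $W^{1,q}_{loc}$, and every point has a coordinate neighbourhood in which at least one of the following holds:
\begin{enumerate}
\item[(a)] the functions $|\rd g_n|^q$ are uniformly integrable;
\item[(b)] $g_n$ is bounded in $C^\alpha$ for some $\alpha\in(0,1)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item Assume $(\mathrm H_2)$. After passing to a subsequence, \eqref{eq:mu} below defines a measure $\mu$ on $S^*\mathcal M$, and $(g,\mu)$ satisfies (V1) and (V2).
\item Assume $(\mathrm H_3)$. Then, in addition, the projection of $\mu$ has a density in $L^{3/2}_{loc}$ and (V3) holds. Thus $(g,\mu)$ solves the Einstein--massless Vlasov system.
\end{enumerate}
\end{theorem}

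A bound in $W^{1,r}_{loc}$ with $r>q$ implies (a). So $(\mathrm H_3)$ implies $(\mathrm H_2)$, and Theorem~\ref{thm:main} implies Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:dust}
Assume $(\mathrm H_2)$ and $g\in W^{1,3}_{loc}$. Let $(u,\ub,\theta^1,\dots,\theta^{d-2})$ be a chart in which $g^{uu}=g^{\ub\ub}=0$ and $\rd_{\theta^A}g_n\to\rd_{\theta^A}g$ in $L^2_{loc}$ for all $A$. Then there are non-negative Radon measures $\nu,\nub$ in this chart such that
\begin{gather}
\int\Ric(g)(X,Y)\,\mathrm{dVol}_g=\int(Xu)(Yu)\,\ud\nu+\int(X\ub)(Y\ub)\,\ud\nub,\label{eq:dust1}\\
\int g^{-1}(\ud u,\ud\varphi)\,\ud\nu=0=\int g^{-1}(\ud\ub,\ud\varphi)\,\ud\nub\label{eq:dust2}
\end{gather}
for all $X,Y,\varphi\in C_c^\infty$.
\end{theorem}

Equations \eqref{eq:dust1}--\eqref{eq:dust2} are the weak Einstein--null dust system of \cite[Definition~2.2]{LR}.

\section{General multiplier estimates}\label{sec:mult}

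\subsection{Preliminaries}
We write $D=-i\rd$ and $\|\cdot\|_r=\|\cdot\|_{L^r(\R^d)}$. A \emph{symbol of degree $k$} is a smooth function on $\R^d\setminus0$ which is positively homogeneous of degree $k$. We use Mikhlin's theorem, the Littlewood--Paley inequality and the maximal theorem \cite{Stein}. We also use the following standard facts, in which $1<r<\infty$.
\begin{enumerate}
\item[(F1)] If $c$ has degree $0$ and $f\in C_c^0$, then $[c(D),f]$ is compact on $L^r$.
\item[(F2)] If $a$ has degree $1$ and $f\in C_c^\infty$, then $[ia(D),f]$ is bounded on $L^r$. It differs from $\rd_\alpha f\,(\rd_{\xi_\alpha}a)(D)$ by an operator which is compact from $L^r_{comp}$ to $L^r_{loc}$.
\item[(F3)] (Friedrichs' lemma; see \cite[Lemma~II.1]{DL}.) Let $\mathcal J_\ep$ be a standard mollifier. If $f$ is bounded and $\rd f,v\in L^3$, then $\rd([\mathcal J_\ep,f]v)\to0$ in $L^{3/2}$ as $\ep\to0$.
\end{enumerate}

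\subsection{Trilinear multipliers}
For a function $\sigma$ on $\{\xi_1+\xi_2+\xi_3=0\}$, let
\[
\Lambda_\sigma(f_1,f_2,f_3)=(2\pi)^{-2d}\int\sigma\,\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,\ud\xi_1\ud\xi_2,
\]
initially for $\hat f_j\in C_c^\infty(\R^d\setminus0)$. Let $\|\sigma\|_*$ be its norm on $L^3\times L^3\times L^3$. When this is finite we extend $\Lambda_\sigma$ by continuity. We use the same notation when the $f_j$ take values in $\Sym$ and $\sigma$ takes values in trilinear forms on $\Sym$.

Write $\om_j=\xi_j/|\xi_j|$ and $\rho=|\xi_1|/|\xi_2|$. A function $\sigma$ which is homogeneous of degree zero is a function of $(\om_1,\om_2,\rho)$. We regard these variables as a point of the manifold with boundary
\[
\cK=\{(\om_1,\om_2,\rho)\in\Sp\times\Sp\times[0,\infty):\om_2+\rho\om_1\ne0\}.
\]
On $\cK$ we always use the normalization
\begin{equation}\label{eq:normal}
\xi_1=\rho\om_1,\qquad\xi_2=\om_2,\qquad\xi_3=-\om_2-\rho\om_1.
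\end{equation}
Then $|\xi_3|$ and $\om_3$ are smooth on $\cK$. Functions in $C_c^\infty(\cK)$ need not vanish on the boundary $\rho=0$, which describes the interaction of one slow wave with two much faster ones. We call $\sigma$ \textbf{admissible} if it belongs to $C_c^\infty(\cK)$ after some permutation of the three frequencies.

We fix a partition of unity by admissible functions. Let $\varphi_*\ge0$ be smooth, equal to $1$ on $[0,1]$ and zero on $[2,\infty)$. Put $\tilde\vartheta_1=\varphi_*(|\xi_1|/|\xi_2|)\varphi_*(|\xi_1|/|\xi_3|)$, define $\tilde\vartheta_2,\tilde\vartheta_3$ by symmetry, and set $\vartheta_j=\tilde\vartheta_j/\sum_k\tilde\vartheta_k$. On the support of $\vartheta_1$ we have $\rho\le2$ and $|\xi_3|\ge|\xi_2|/3$. So $\vartheta_1\in C_c^\infty(\cK)$. Also $\vartheta_1=1$ near $\rho=0$.

The first estimate is proved by the method of Coifman and Meyer \cite{CM}.

\begin{lemma}\label{lem:CM}
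There is $N=N(d)$ such that $\|\sigma\|_*\le C\|\sigma\|_{C^N}$ for $\sigma\in C_c^\infty(\cK)$. The constant depends only on a compact set containing the support of $\sigma$.
\end{lemma}
\begin{proof}
On the support, $|\xi_1|\ls|\xi_2|\sim|\xi_3|$. Take $\varphi\in C_c^\infty(0,\infty)$ with $\sum_{j\in\mathbb Z}\varphi(2^{-j}t)=1$. Extend the function $\sigma(\om_1,\om_2,t_1/t_2)\varphi(t_2)$ of $(\om_1,\om_2,t_1,t_2)$ to a large torus of dimension $2d+2$, with comparable $C^N$ norm, and expand it in a Fourier series. This writes $\sigma$ as a sum over lattice points $l=(l_1,l_2,l_3,l_4)$, with coefficients $O(\langle l\rangle^{-N}\|\sigma\|_{C^N})$, of the functions
\[
e^{il_1\cdot\om_1}e^{il_2\cdot\om_2}\sum_jm_1(2^{-j}\xi_1)\,m_2(2^{-j}\xi_2)\,m_3(2^{-j}\xi_3).
\]
Here $m_1=e^{il_3|\xi|}\varphi_0(|\xi|)$, $m_2=e^{il_4|\xi|}\varphi_1(|\xi|)$ and $m_3=\varphi_1(|\xi|)$. The cutoffs $\varphi_0\in C_c^\infty(\R)$ and $\varphi_1\in C_c^\infty(0,\infty)$ are fixed, and $\varphi_0=1$ near $0$.

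Splitting the exponential into cosine and sine gives $m_1=m'+|\xi|m''$ with $m',m''\in C_c^\infty(\R^d)$. So the kernel of $m_1(D)$ is $O(\langle l\rangle^C\langle x\rangle^{-d-1})$, and $\sup_j|m_1(2^{-j}D)f|$ is controlled by the maximal function of $f$. We bound the sum over $j$ by this maximal function in the first argument and by square functions in the other two. The angular factors are Mikhlin multipliers. Each term therefore has norm $O(\langle l\rangle^{C(d)})$, and the series converges for large $N$.
\end{proof}

This contains a case of Calder\'on's commutator theorem \cite{Calderon}.

\begin{corollary}\label{cor:Cal}
If $a$ has degree $1$, $v\in L^3$, and $f\in W^{1,3}(\R^d)$ up to an additive constant, then $\|[a(D),f]v\|_{3/2}\ls\|\rd f\|_3\|v\|_3$.
\end{corollary}
\begin{proof}
We have $\int([a(D),f]v)v'=\Lambda_\sigma(|D|f,v,v')$ with $\sigma=(a(\xi_1+\xi_2)-a(\xi_2))/|\xi_1|$. The function $\vartheta_1\sigma$ is admissible, because the numerator is smooth on $\cK$ and vanishes at $\rho=0$. So are $\vartheta_2\sigma$ and $\vartheta_3\sigma$, because on their supports $|\xi_1|$ is comparable to the largest frequency.
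\end{proof}

\subsection{Nearly collinear interactions}
Let $\cK_0=\{\om_1=\pm\om_2\}\subset\cK$.

\begin{proposition}\label{prop:collinear}
There are functions $\chi_\delta\in C^\infty(\cK)$, each equal to $1$ near $\cK_0$, with the following property. If $\sigma\in C_c^\infty(\cK)$ vanishes on $\cK_0$, then $\|\chi_\delta\sigma\|_*\le C_\sigma\delta^{1/2}$ for small $\delta>0$.
\end{proposition}
\begin{proof}
Let $e$ range over a maximal $\delta$-separated subset of $\Sp$. Call a family $(b_e)$ of symbols of degree $0$ \emph{adapted} if, on the unit sphere, $b_e$ is supported in $\{|\om\wedge e|\ls\delta\}$ and its derivatives of each order $k$ are $O(\delta^{-k})$.

\pfstep{Step~1: An estimate for adapted families} We claim that
\begin{equation}\label{eq:caps}
\Big(\sum_e\|b_e(D)f\|_3^3\Big)^{1/3}\ls\delta^{-1/6}\|f\|_3.
\end{equation}
After dilating the directions orthogonal to $e$ by $\delta^{-1}$, the $b_e$ obey Mikhlin's condition uniformly. Linear changes of variables preserve multiplier norms, so the $b_e(D)$ are uniformly bounded on $L^r$ for $r=6(d-1)$. There are $O(\delta^{1-d})$ of them. Hence $f\mapsto(b_e(D)f)_e$ has norm $O(\delta^{-1/6})$ from $L^r$ to $\ell^rL^r$. By Plancherel's theorem and bounded overlap, it has norm $O(1)$ from $L^2$ to $\ell^2L^2$. Interpolation gives \eqref{eq:caps}.

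\pfstep{Step~2: The cutoff} Choose an adapted partition of unity $(\beta_e)$ with $\beta_e$ supported in $|\om-e|\le2\delta$. Choose an adapted family $(\beta'_e)$ with $\beta'_e=1$ where $|\om\wedge e|\le3\delta$. Set
\[
\chi_\delta=\sum_e\beta_e(\om_1)\beta'_e(\om_2).
\]
This equals $1$ when $\om_1$ is within $\delta$ of $\pm\om_2$. On the support of $\sigma\beta_e(\om_1)\beta'_e(\om_2)$, \eqref{eq:normal} gives $|\om_3\wedge e|\le C_\sigma\delta$. We may therefore insert a third adapted factor $\beta''_e(\om_3)$ without changing the product.

\pfstep{Step~3: The gain} The components of $\om_1\wedge\om_2$ vanish exactly on the submanifold $\cK_0$, and their differentials span its conormal bundle. By Taylor's formula and a partition of unity, $\sigma=\sigma^{\alpha\beta}(\om_1\wedge\om_2)_{\alpha\beta}$ with $\sigma^{\alpha\beta}\in C_c^\infty(\cK)$. Writing $\om^\perp=\om-(\om\cdot e)e$, we have
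\[
\om_1\wedge\om_2=\om_1^\perp\wedge\om_2+(\om_1\cdot e)\,e\wedge\om_2^\perp.
\]
Multiplication by a component of $\delta^{-1}\om^\perp$ preserves adapted families. Hence $\chi_\delta\sigma$ is a sum of boundedly many terms
\[
\delta\sum_e\sigma^{\alpha\beta}\,b^1_e(\om_1)b^2_e(\om_2)b^3_e(\om_3)
\]
with each $(b_e^j)$ adapted. Apply Lemma~\ref{lem:CM} to $\sigma^{\alpha\beta}$, with inputs $b^j_e(D)f_j$. H\"older's inequality in $e$ and \eqref{eq:caps} then bound the norm of each term by $C\delta\cdot\delta^{-1/2}$.
\end{proof}

\section{Existence of the Vlasov field}\label{sec:measure}

In this section we assume $(\mathrm H_2)$ and write $h_n=g_n-g$.

\subsection{The defect measure}
It is convenient to work on all of $\R^d$. Near a point $x_*$, take a coordinate ball on which (a) or (b) holds. Take it so small that $g$, and $g_n$ for large $n$, have values in a compact convex set of Lorentzian matrices. Let $0\le\chi\le1$ be a cutoff supported in this ball and equal to $1$ on a smaller ball $U\ni x_*$. Replace $g_n$ by $\chi g_n+(1-\chi)g(x_*)$, and similarly for $g$.

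From now on, therefore, the metrics are defined on $\R^d$ and equal one constant matrix outside a fixed compact set. The convergence and the bounds in $(\mathrm H_q)$ hold globally, and $g_n$ is vacuum in $U$. Note that $h_n\rightharpoonup0$ in $W^{1,q}$.

By the theorem of G\'erard \cite{Gerard} and Tartar \cite{Tartar}, after passing to a subsequence there is a non-negative Hermitian matrix $\bmu=(\bmu^{IJ})$ of Radon measures on $\R^d\times\Sp$ such that
\begin{equation}\label{eq:H}
\lim_{n\to\infty}\int f\,\big(c(D)\rd_\alpha h_n^I\big)\,\rd_\beta h_n^J\,\ud x=\int f(x)c(\xi)\xi_\alpha\xi_\beta\,\ud\bmu^{IJ}
\end{equation}
for continuous $f$ and symbols $c$ of degree $0$. For a bilinear form $F$ on $\Sym$, write $F:\bmu=F_{IJ}\bmu^{IJ}$. Over $U$ we define
\begin{equation}\label{eq:mu}
\mu=\tfrac14\sqrt{|g|}\,\mathbf 1_{\{p=0\}}\,\langle\cdot,\cdot\rangle_g:\bmu.
\end{equation}

The measure $\sqrt{|g|}\,\bmu$ expresses the limits of $\int(Ah_n^I)h_n^J\,\mathrm{dVol}_g$, for second order pseudodifferential operators $A$, in terms of the principal symbol of $A$. It is thus local and tensorial, and \eqref{eq:mu} is independent of the chart and of $\chi$. A diagonal argument over countably many balls $U$ defines $\mu$ over all of $\mathcal M$. It suffices to prove Theorem~\ref{thm:main} in each $U$.

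Since $h_n$ is real, the map $\xi\mapsto-\xi$ takes $\bmu^{IJ}$ to $\bmu^{JI}$. Hence $\mu$ is even in $\xi$.

The projection of $\tr\bmu$ to $\R^d$ is the weak limit of $|\rd h_n|^2\,\ud x$. Under $(\mathrm H_3)$ it has a density in $L^{3/2}$, and so does the projection of $\mu$. In that case \eqref{eq:H} extends by density to $f\in L^3$.

\subsection{A div-curl lemma}
Conditions (a) and (b) are used only in the next lemma. The truncation in its proof is a familiar device; compare \cite{CDM}.

\begin{lemma}\label{lem:divcurl}
Assume $(\mathrm H_q)$. Let $\psi_n=c(D)(\zeta h_n^I)$, where $c$ has degree $0$ and $\zeta\in C_c^\infty(\R^d)$. Let $Z_n$ be vector fields bounded in $L^{q/(q-1)}(\R^d)$, with $\dv Z_n$ bounded in $L^1(\R^d)$. Then $\int Z_n\cdot\rd\psi_n\to0$.
\end{lemma}
\begin{proof}
By cutting off and mollifying,
\begin{equation}\label{eq:ibp}
\Big|\int Z_n\cdot\rd\psi\Big|\le C\|\psi\|_\infty\qquad\text{for }\psi\in W^{1,q}\cap L^\infty.
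\end{equation}
In case (b), $\zeta h_n\to0$ in $C^{\alpha/2}$ with fixed compact support. Hence $\|\psi_n\|_\infty\to0$, and we are done.

In case (a), for each $\ep>0$ the sequence $\rd(\zeta h_n)$ lies within $\ep$ in $L^q$ of a sequence bounded in $L^{2q}$. By Mikhlin's theorem, $\rd\psi_n$ has the same property. Thus $\|\mathbf 1_{O_n}\rd\psi_n\|_q\to0$ whenever $|O_n|\to0$.

Truncate the real and imaginary parts of $\psi_n$ at height $t_n=\|\psi_n\|_q^{1/2}$, which tends to zero. By \eqref{eq:ibp}, the truncated function contributes $O(t_n)$. The gradient of the remainder is bounded by $\mathbf 1_{O_n}|\rd\psi_n|$, where $O_n=\{|\psi_n|>t_n\}$. Since $|O_n|\le t_n^q$, its contribution also tends to zero.
\end{proof}

\subsection{The Einstein equations for the limit}

\begin{proof}[Proof of part (1) of Theorem~\ref{thm:main}]
\pfstep{Step~1: Polarization} Let $\zeta\in C_c^\infty(U)$ and $Z_n^\alpha=\zeta(L_{g_n}^{\alpha\beta}\rd_\beta g_n)^I$. By \eqref{eq:Ric}, $\dv Z_n$ is bounded in $L^1$. Apply Lemma~\ref{lem:divcurl} with $q=2$ and $\psi_n=c(D)h_n^J$. Since $g_n\to g$ uniformly and $\rd\psi_n\rightharpoonup0$, we may replace $Z_n^\alpha$ by $\zeta(L_g^{\alpha\beta}\rd_\beta h_n)^I$ in the conclusion. Then \eqref{eq:H} gives
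\[
\sum_KE_g(\xi)_{IK}\,\bmu^{JK}=0\quad\text{over }U.
\]
Thus, at almost every point, the density of $\bmu$ with respect to $\tr\bmu$ has the form $\sum_iu_i\otimes\bar u_i$ with $u_i\in\ker E_g(\xi)$. Lemma~\ref{lem:alg} gives $\mu\ge0$, and (V1) holds by definition. Lemma~\ref{lem:dQ} gives
\begin{equation}\label{eq:dQmu}
(\mathfrak dQ):\bmu=2(\mathfrak dp)\,\mu\quad\text{over }U.
\end{equation}

\pfstep{Step~2: Passing to the limit} Take $\gamma=g_n$ and $k\in C_c^\infty(U)$ in \eqref{eq:var}. The coefficients converge uniformly, and terms linear in $\rd h_n$ tend to zero. The derivative of $p$ in the direction $k$ is $-k(\xi^\sharp,\xi^\sharp)$. So \eqref{eq:H} and \eqref{eq:dQmu} give
\begin{equation}\label{eq:defect}
\tfrac12\int M'_g[k]\rd h_n\cdot\rd h_n\to-\int k(\xi^\sharp,\xi^\sharp)\,\ud\mu.
\end{equation}
Consequently
\begin{equation}\label{eq:G}
\int G^{\alpha\beta}(g)k_{\alpha\beta}\sqrt{|g|}\,\ud x=\int k(\xi^\sharp,\xi^\sharp)\,\ud\mu.
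\end{equation}
This extends to compactly supported $k\in C^0\cap W^{1,2}$. By (V1), $G(g)$ is trace-free. Since $d\ge3$, it equals $\Ric(g)$, and (V2) follows.
\end{proof}

\section{Reduction of the Vlasov equation to a cubic term}\label{sec:reduction}

In this section and the next we assume $(\mathrm H_3)$. Finite sums of products $\phi(x)a(\xi)$ are dense in $C^1_c(U\times\Sp)$, so it suffices to prove (V3) for such products. If $a$ is even, then $\{p,\phi a\}$ is odd and its integral vanishes. We therefore fix a real \emph{odd} symbol $a$ of degree $1$, and must show that
\[
\mathcal D(\phi):=\int\{p,\phi a\}\,\ud\mu
\]
vanishes for $\phi\in C_c^\infty(U)$.

The operator $A=ia(D)$ is real and skew-adjoint. By Euler's identity, $A=a^\alpha(D)\rd_\alpha$ with $a^\alpha=\rd_{\xi_\alpha}a$. Put $f_n=M_{g_n}-M_g$. By the chain rule,
\begin{equation}\label{eq:fn}
\|f_n\|_\infty\to0,\qquad\|\rd f_n-M'_g[\rd h_n]\|_3\to0.
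\end{equation}
Cutoffs can be moved freely through $[A,f_n]$. Indeed, for $\zeta\in C_c^\infty$,
\begin{equation}\label{eq:move}
[A,\zeta f_n]v=\zeta[A,f_n]v+[A,\zeta](f_nv)=[A,f_n](\zeta v)+f_n[A,\zeta]v.
\end{equation}
By (F2), the terms containing $[A,\zeta]$ have $L^3$ norm $o(1)\|v\|_3$. Likewise $[A,\zeta]h_n\to0$ in $L^3$.

\begin{proposition}\label{prop:reduction}
For every $\phi\in C_c^\infty(U)$,
\begin{equation}\label{eq:reduction}
2\mathcal D(\phi)=\lim_{n\to\infty}\int\phi\,\big([A,f_n]\rd h_n-M'_g[Ah_n]\rd h_n\big)\cdot\rd h_n.
\end{equation}
\end{proposition}
\begin{proof}
Every real $\phi\in C_c^\infty(U)$ is a difference of two squares of such functions. So we may assume $\phi=\theta^2$ with $\theta\in C_c^\infty(U)$. The operator $B=\theta A\theta$ is skew-adjoint. For $\gamma\in\{g_n,g\}$ set
\[
\mathcal I(\gamma)=\int M_\gamma\rd\gamma\cdot[\rd,B]\gamma-\tfrac12[B,M_\gamma]\rd\gamma\cdot\rd\gamma+\tfrac12M'_\gamma[B\gamma]\rd\gamma\cdot\rd\gamma.
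\]
This is well defined by Corollary~\ref{cor:Cal}.

\pfstep{Step~1: Testing the equation against $B\gamma$} We claim that
\begin{equation}\label{eq:I}
\mathcal I(g_n)=0,\qquad\mathcal I(g)=\int(Bg)(\xi^\sharp,\xi^\sharp)\,\ud\mu.
\end{equation}
In both cases $G(\gamma)\in L^{3/2}(U)$; for $\gamma=g$ this follows from \eqref{eq:G}. By \eqref{eq:var}, $S=-\dv(M_\gamma\rd\gamma)$ belongs to $L^{3/2}(U)$. Let $\gamma_\ep=\mathcal J_\ep\gamma$. By (F3), $S_\ep=-\dv(M_\gamma\rd\gamma_\ep)$ tends to $S$ in $L^{3/2}_{loc}(U)$. Since $M_\gamma$ is symmetric and $B$ is skew-adjoint,
\[
\int S_\ep\cdot B\gamma_\ep=\int M_\gamma\rd\gamma_\ep\cdot[\rd,B]\gamma_\ep-\tfrac12[B,M_\gamma]\rd\gamma_\ep\cdot\rd\gamma_\ep.
\]
Let $\ep\to0$ and add $\frac12\int M'_\gamma[B\gamma]\rd\gamma\cdot\rd\gamma$ to both sides. We obtain $\int G^{\alpha\beta}(\gamma)(B\gamma)_{\alpha\beta}\sqrt{|\gamma|}=\mathcal I(\gamma)$, which is \eqref{eq:I}.

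\pfstep{Step~2: The quadratic terms} By uniform convergence,
\begin{equation}\label{eq:split}
\mathcal I(g_n)=\mathcal Q(g_n)-\tfrac12N_n(\rd g_n,\rd g_n)+o(1),
\end{equation}
where
\begin{align*}
\mathcal Q(w)&=\int M_g\rd w\cdot[\rd,B]w-\tfrac12[B,M_g]\rd w\cdot\rd w+\tfrac12M'_g[Bg]\rd w\cdot\rd w,\\
N_n(v,v')&=\int\big([B,f_n]v-M'_g[Bh_n]v\big)\cdot v'.
\end{align*}
Here $\mathcal Q$ is a fixed bounded quadratic form on $W^{1,3}(U)$, and $\mathcal Q(g)=\mathcal I(g)$. Since $h_n\rightharpoonup0$, we have $\mathcal Q(g_n)=\mathcal I(g)+\mathcal Q(h_n)+o(1)$. We find the limits of the three terms of $\mathcal Q(h_n)$ from \eqref{eq:H} and \eqref{eq:dQmu}.

For the first term, $[\rd_\alpha,B]h_n-\rd_\alpha\phi\,Ah_n\to0$ in $L^3$. The limit is real, and
\[
2\operatorname{Re}M_g(\xi\otimes\bar u)\cdot(\ud\phi\otimes u)=\rd_\alpha\phi\,(\rd_{\xi_\alpha}Q)(u,\bar u).
\]
So the first term tends to $\int a\,\rd_\alpha\phi\,\rd_{\xi_\alpha}p\,\ud\mu$.

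For the second term, apply (F2) to smooth $W^{1,3}$ approximations of the entries of $M_g$. Corollary~\ref{cor:Cal} controls the approximation error uniformly in $n$. The limit is
\[
-\tfrac12\int\phi\,a^\alpha\,\rd_{x^\alpha}Q_g:\ud\bmu=-\int\phi\,a^\alpha\,\rd_{x^\alpha}p\,\ud\mu.
\]

The third term tends to $-\mathcal I(g)$, by \eqref{eq:I} and by \eqref{eq:defect} with $k=Bg\in L^3$. Altogether, $\mathcal Q(g_n)\to\mathcal D(\phi)$.

\pfstep{Step~3: The remaining terms} The forms $N_n$ are symmetric and uniformly bounded on $L^3\times L^3$. Fix $v\in C_c^\infty$. By \eqref{eq:fn}, up to errors tending to zero in $L^3$,
\[
[B,f_n]v=\theta a^\alpha(D)\big(\theta M'_g[\rd_\alpha h_n]v\big),\qquad M'_g[Bh_n]v=\theta M'_g\big[a^\alpha(D)(\theta\rd_\alpha h_n)\big]v.
\]
By (F1), the difference tends to zero in $L^3$. It has fixed compact support, so $N_n(v,\cdot)\to0$ in the dual norm of $L^3$. By density this also holds for $v=\rd g$. Now \eqref{eq:I} and \eqref{eq:split} give $2\mathcal D(\phi)=\lim N_n(\rd h_n,\rd h_n)$. Moving the factors $\theta$ by \eqref{eq:move} yields \eqref{eq:reduction}.
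\end{proof}

We next freeze the coefficients. Passing to a further subsequence, which does not change $\mu$, assume that $|\rd h_n|^3\,\ud x$ converges weakly to a finite measure $\mm$.

Fix $x_0\in U$ and put $\eta=g(x_0)$. Let $\mathbb B_r\subset U$ be the ball of radius $r$ about $x_0$, and $\varpi(r)=\sup_{\mathbb B_r}|g-\eta|$. For $0\le\zeta\in C_c^\infty(\mathbb B_r)$, write
\[
w_n=\zeta h_n,\qquad z_n=|D|w_n,\qquad\|\zeta\|_\mm=\Big(\int\zeta^3\,\ud\mm\Big)^{1/3}=\lim_n\|\rd w_n\|_3.
\]
Then $\limsup\|z_n\|_3\ls\|\zeta\|_\mm$. \textbf{Until the end of Section~\ref{sec:cubic}, constants in $\ls$ are independent of $r$ and $\zeta$, and $p,H,E,Q,V$ without subscripts refer to $\eta$.}

Using \eqref{eq:normal}, define on $\cK$
\begin{equation}\label{eq:s}
s=\vartheta_1\frac{a(\xi_1)+a(\xi_2)+a(\xi_3)}{|\xi_1||\xi_2||\xi_3|}=\frac{\vartheta_1}{|\xi_3|}\Big(a(\om_1)-\frac{a(\om_2+\rho\om_1)-a(\om_2)}\rho\Big).
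\end{equation}
Then $s\in C_c^\infty(\cK)$. Since $a$ is odd, it is linear on every line through the origin. Hence \emph{$s$ vanishes on $\cK_0$}.

\begin{corollary}\label{cor:frozen}
$\limsup_n|2\mathcal D(\zeta^3)-i\Lambda_{sV}(z_n,z_n,z_n)|\ls\varpi(r)\|\zeta\|_\mm^3$.
\end{corollary}
\begin{proof}
Take $\phi=\zeta^3$ in \eqref{eq:reduction} and distribute the three cutoffs by \eqref{eq:move}:
\[
2\mathcal D(\zeta^3)=\lim_n\int\big([A,\zeta f_n]\rd w_n-M'_g[Aw_n]\rd w_n\big)\cdot\rd w_n.
\]
By \eqref{eq:fn}, $\limsup\|\rd(\zeta f_n-M'_\eta[w_n])\|_3\ls\varpi(r)\|\zeta\|_\mm$. By Corollary~\ref{cor:Cal} and H\"older's inequality we may, with the stated error, replace the integral by $T(w_n)$, where
\[
T(w)=\int\big([A,M'_\eta[w]]\rd w-M'_\eta[Aw]\rd w\big)\cdot\rd w.
\]
Since $a(\xi_1+\xi_2)=-a(\xi_3)$, the symbol of $T$ is
\[
i\big(a(\xi_1)+a(\xi_2)+a(\xi_3)\big)\,M'_\eta[u_1](\xi_2\otimes u_2)\cdot(\xi_3\otimes u_3).
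\]
The three inputs are equal, so we may symmetrize this to $\frac i3(\sum a(\xi_j))V$. Insert $1=\sum\vartheta_j$. The three pieces contribute equally, so $T(w)=i\Lambda_{sV}(|D|w,|D|w,|D|w)$. Both sides are continuous on $W^{1,3}$, so the identity applies to $w_n$.
\end{proof}

\section{Vanishing of the cubic term and the proof of Theorem~\ref{thm:main}}\label{sec:cubic}

\begin{definition}
A trilinear multiplier $\sigma$ with $\|\sigma\|_*<\infty$ is \textbf{negligible} (at $x_0$) if for every $\ep>0$ there is $r>0$ such that
\[
\limsup_n|\Lambda_\sigma(z_n,z_n,z_n)|\le\ep\|\zeta\|_\mm^3\qquad\text{for all }0\le\zeta\in C_c^\infty(\mathbb B_r).
\]
\end{definition}

The negligible multipliers form a vector space which is closed under convergence in $\|\cdot\|_*$. Our aim is to show that it contains $sV$. We first exhibit two families of negligible multipliers.

\subsection{A wave equation without a gauge}
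Since $g$ need not be smooth, we also use $\tilde w_n=\zeta(g_n-\tilde g)$, where $\tilde g$ is smooth. The difference $w_n-\tilde w_n=\zeta(\tilde g-g)$ is independent of $n$. It can be made arbitrarily small in $W^{1,3}$.

\begin{lemma}\label{lem:wave}
Fix $\zeta$ and $\tilde g$, and let $R=c(D)\Pi(D)$ with $c$ a scalar symbol of degree $0$. Then $L_{g_n}\tilde w_n$ and $P_{g_n}R\tilde w_n$ are bounded in $L^{3/2}(\R^d)$.
\end{lemma}
\begin{proof}
By \eqref{eq:Ric}, $|L_{g_n}g_n|\le C|\rd g_n|^2$ in $U$. The Leibniz rule gives the first bound. Since $\Pi(D)$ annihilates $\rd\odot Y$ for every $Y\in L^3$, we have $RP_{g_n}\tilde w_n=RL_{g_n}\tilde w_n$. This is bounded in $L^{3/2}$. Finally,
\[
P_{g_n}R\tilde w_n-RP_{g_n}\tilde w_n=[g_n^{\alpha\beta},\rd_\alpha R]\rd_\beta\tilde w_n+(\rd_\alpha g_n^{\alpha\beta})R\rd_\beta\tilde w_n,
\]
which is bounded in $L^{3/2}$ by Corollary~\ref{cor:Cal} and H\"older's inequality.
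\end{proof}

\subsection{Multipliers containing the linearized Ricci operator}

\begin{proposition}\label{prop:typeI}
Let $\sigma$ be admissible and $j\in\{1,2,3\}$. The multiplier obtained from $\sigma(u_1,u_2,u_3)$ by replacing $u_j$ with $E(\om_j)u_j$ is negligible.
\end{proposition}
\begin{proof}
We have $E(D/|D|)z_n=-|D|^{-1}L_\eta w_n$. By Lemma~\ref{lem:CM}, it suffices to prove
\begin{equation}\label{eq:Esmall}
\limsup_n\||D|^{-1}L_\eta w_n\|_3\ls\varpi(r)\|\zeta\|_\mm.
\end{equation}
Write
\[
L_\eta w_n=L_{g_n}\tilde w_n+\big((L_\eta-L_{g_n})w_n+L_{g_n}(w_n-\tilde w_n)\big)=:S_n+\dv Z_n.
\]
Here $S_n$ is bounded in $L^{3/2}$ by Lemma~\ref{lem:wave}, and
\[
\limsup_n\|Z_n\|_3\ls\varpi(r)\|\zeta\|_\mm+\|\rd(\zeta(\tilde g-g))\|_3.
\]
We interpolate pointwise, as in Hedberg \cite{Hedberg}. Let $\Delta_k$, $k\in\mathbb Z$, be Littlewood--Paley projections, and let $\mathbf M$ be the maximal operator. We have both $|\Delta_kL_\eta w_n|\ls4^k\|w_n\|_\infty$ and $|\Delta_kS_n|\ls\mathbf MS_n$. Hence
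\[
2^{-k}|\Delta_kL_\eta w_n|\ls2^{-k}|\Delta_k\dv Z_n|+\min\{2^k\|w_n\|_\infty,\,2^{-k}\mathbf MS_n\}.
\]
The $\ell^2_k$ norm of the minimum is $\ls(\|w_n\|_\infty\mathbf MS_n)^{1/2}$. The Littlewood--Paley inequality and the maximal theorem give
\[
\||D|^{-1}L_\eta w_n\|_3\ls\|Z_n\|_3+\|w_n\|_\infty^{1/2}\|S_n\|_{3/2}^{1/2}.
\]
Let $n\to\infty$ and then $\tilde g\to g$ to obtain \eqref{eq:Esmall}.
\end{proof}

\subsection{Multipliers coming from the stress-energy tensor}
Write $\Pi_j=\Pi(\om_j)$, and define the covector
\begin{equation}\label{eq:ell}
\ell=\frac{p(\xi_2)\xi_3+p(\xi_3)\xi_2}{|\xi_1||\xi_2||\xi_3|}=\frac{|\xi_2|}{|\xi_1|}p(\om_2)\om_3+\frac{|\xi_3|}{|\xi_1|}p(\om_3)\om_2.
\end{equation}
The two terms are singular at $\rho=0$. Their sum is smooth on $\cK$, since \eqref{eq:normal} gives
\begin{equation}\label{eq:ell2}
|\xi_3|\,\ell=-p(\om_2)\,\om_1+\big(2(\om_1|\om_2)+\rho\,p(\om_1)\big)\om_2.
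\end{equation}

\begin{proposition}\label{prop:typeII}
If $\sigma\in C_c^\infty(\cK)$, then $\ell_\kappa\,\sigma(u_1,\Pi_2u_2,\Pi_3u_3)$ is negligible for each component $\ell_\kappa$ of $\ell$.
\end{proposition}
\begin{proof}
Taking components, it suffices to treat $\sigma W$, where $\sigma\in C_c^\infty(\cK)$ is scalar and
\[
W=\ell_\kappa\,u_1^I(\Pi_2u_2)^J(\Pi_3u_3)^K.
\]

\pfstep{Step~1: The conservation law} For scalar functions $v,v'$ put
\[
\Theta_\gamma^\alpha[v,v']=\gamma^{\alpha\beta}(\rd_\beta v\,\rd_\kappa v'+\rd_\beta v'\,\rd_\kappa v)-\delta^\alpha_\kappa\gamma^{\beta\lambda}\rd_\beta v\,\rd_\lambda v'.
\]
Then
\begin{equation}\label{eq:cons}
\dv\Theta_\gamma[v,v']=P_\gamma v\,\rd_\kappa v'+P_\gamma v'\,\rd_\kappa v-(\rd_\kappa\gamma^{\beta\lambda})\rd_\beta v\,\rd_\lambda v'.
\end{equation}
By (F3), this holds for $\gamma=g_n$ whenever $v,v'\in W^{1,3}$ and $P_\gamma v,P_\gamma v'\in L^{3/2}$.

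\pfstep{Step~2: Product multipliers} Let $c_1,c_2$ have degree $0$. We show that $c_1(\om_1)c_2(\om_2)W$ is negligible. Set
\[
\psi_n=c_1(D)w_n^I,\qquad v_n=c_2(D)(\Pi(D)w_n)^J,\qquad v_n'=(\Pi(D)w_n)^K.
\]
By \eqref{eq:cons} for the constant metric $\eta$, and by density,
\begin{equation}\label{eq:product}
i\Lambda_{c_1c_2W}(z_n,z_n,z_n)=\int\rd\psi_n\cdot\Theta_\eta[v_n,v'_n].
\end{equation}
The same formula with general inputs shows that $\|c_1c_2W\|_*<\infty$.

The kernel of $\rd c_1(D)$ is $O(|x|^{-d-1})$ away from the origin. Since $w_n\to0$ in $L^3$ and $\operatorname{supp}\zeta$ is compact in $\mathbb B_r$, we have $\rd\psi_n\to0$ in $L^3(\R^d\setminus\mathbb B_r)$. Therefore replacing $\Theta_\eta$ by $\Theta_{g_n}$ changes \eqref{eq:product} by at most $C\varpi(r)\|\zeta\|_\mm^3+o(1)$.

Next, define $\tilde v_n,\tilde v_n'$ in the same way as $v_n,v_n'$, but from $\tilde w_n$. Replacing $v_n,v'_n$ by $\tilde v_n,\tilde v_n'$ makes an error which tends to zero as $\tilde g\to g$, uniformly in $n$. The vector field $\Theta_{g_n}[\tilde v_n,\tilde v'_n]$ is bounded in $L^{3/2}$. By Lemma~\ref{lem:wave} and \eqref{eq:cons}, its divergence is bounded in $L^1$. By Lemma~\ref{lem:divcurl} with $q=3$, its pairing with $\rd\psi_n$ tends to zero. We conclude that
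\[
\limsup_n|\Lambda_{c_1c_2W}(z_n,z_n,z_n)|\ls\varpi(r)\|\zeta\|_\mm^3.
\]

\pfstep{Step~3: General multipliers} By \eqref{eq:ell} and $p\Pi=\Pi E$,
\begin{equation}\label{eq:W}
W=\frac{|\xi_2|}{|\xi_1|}\om_{3,\kappa}\,u_1^I(\Pi_2E(\om_2)u_2)^J(\Pi_3u_3)^K+\frac{|\xi_3|}{|\xi_1|}\om_{2,\kappa}\,u_1^I(\Pi_2u_2)^J(\Pi_3E(\om_3)u_3)^K.
\end{equation}
The coefficients become admissible after multiplication by $\vartheta_2$ or $\vartheta_3$. By Proposition~\ref{prop:typeI}, $(\vartheta_2+\vartheta_3)c_1c_2W$ is negligible. By Step~2, so is $\vartheta_1c_1c_2W$.

Sums of products $c_1(\om_1)c_2(\om_2)$ are dense in $C^N(\Sp\times\Sp)$. By Lemma~\ref{lem:CM}, $\vartheta_1\sigma_0W$ is therefore negligible for every smooth $\sigma_0(\om_1,\om_2)$. Choose $\sigma_0=\sigma|_{\rho=0}$. Then $\sigma-\vartheta_1\sigma_0=\rho\sigma'$ with $\sigma'\in C_c^\infty(\cK)$. The factor $\rho$ cancels the denominators in \eqref{eq:W}, so $\rho\sigma'W$ is negligible by Proposition~\ref{prop:typeI}.
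\end{proof}

\subsection{Removing the gauge components}
Let $V_\Pi(u_1,u_2,u_3)=V(\Pi_1u_1,\Pi_2u_2,\Pi_3u_3)$.

\begin{proposition}\label{prop:gauge}
The multiplier $s(V-V_\Pi)$ is negligible.
\end{proposition}
\begin{proof}
Put $v_j=\Pi_ju_j$. Then
\[
V-V_\Pi=V(u_1,u_2-v_2,u_3)+V(u_1,v_2,u_3-v_3)+V(u_1-v_1,v_2,v_3).
\]

\pfstep{Step~1: The two high frequencies} For $j=2,3$ we have $u_j-v_j=\xi_j\odot X_j$, where $X_j$ is linear in $u_j$ with coefficients smooth on $\cK$. Apply \eqref{eq:Ward} with the indices permuted. By \eqref{eq:Q} and $E\Pi=E$, each resulting term has coefficients smooth on $\cK$ and depends on some $u_k$ only through $E(\om_k)u_k$. After multiplication by $s$, these terms are negligible by Proposition~\ref{prop:typeI}.

\pfstep{Step~2: The low frequency} Write $u_1-v_1=\om_1\odot X$, where $X$ is linear in $u_1$ with coefficients smooth in $\om_1$. Here \eqref{eq:Ward} has to be divided by $\rho$:
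\begin{align*}
V(\om_1\odot X,v_2,v_3)={}&Q(\xi_2)(v_2,\om_1\odot v_3X)+Q(\xi_3)(v_3,\om_1\odot v_2X)\\
&+\rho^{-1}\big((X|\xi_3)Q(\xi_2)+(X|\xi_2)Q(\xi_3)\big)(v_2,v_3).
\end{align*}
The first line is handled as in Step~1. For the second, set $Y_j=H(\xi_j)v_j$ for $j=2,3$. Since $H$ is linear in $\xi$,
\[
H(\xi_2)v_3=-Y_3-\rho H(\om_1)v_3,\qquad H(\xi_3)v_2=-Y_2-\rho H(\om_1)v_2.
\]
By \eqref{eq:Q}, \eqref{eq:Esym} and $\xi_2+\xi_3=-\rho\om_1$, the second line equals $\sqrt{|\eta|}$ times
\[
\tfrac12|\xi_3|(X|\ell)\langle v_2,v_3\rangle-(X|\om_1)(Y_2|Y_3)+(X|\xi_3)\big(Y_2|H(\om_1)v_3\big)+(X|\xi_2)\big(Y_3|H(\om_1)v_2\big).
\]
All coefficients are now smooth on $\cK$. After multiplication by $s$, the first term is negligible by Proposition~\ref{prop:typeII}. By the last identity in \eqref{eq:Pi}, $Y_j$ is a linear function of $E(\om_j)u_j$ with smooth coefficients. So the other three terms are negligible by Proposition~\ref{prop:typeI}.
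\end{proof}

\subsection{Putting everything together}

\begin{proposition}\label{prop:final}
The multiplier $sV$ is negligible.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:gauge}, it suffices to treat $sV_\Pi$. This belongs to $C_c^\infty(\cK)$ and vanishes on $\cK_0$. By Proposition~\ref{prop:collinear}, it is the limit in $\|\cdot\|_*$ of $(1-\chi_\delta)sV_\Pi$ as $\delta\to0$. It therefore suffices to treat the latter for fixed $\delta$.

We claim that $p(\om_1)^2+|\ell|^2>0$ on $\cK\setminus\cK_0$. Suppose that $p(\om_1)=0$ and $\ell=0$ at a point where $\om_1,\om_2$ are linearly independent. Then \eqref{eq:ell2} gives $p(\om_2)=(\om_1|\om_2)=0$. So $\om_1,\om_2$ span a totally null plane, which is impossible in Lorentzian signature.

Hence $s_\delta=(1-\chi_\delta)s/(p(\om_1)^2+|\ell|^2)$ belongs to $C_c^\infty(\cK)$, and
\[
(1-\chi_\delta)sV_\Pi=s_\delta\,p(\om_1)^2V_\Pi+\sum_\kappa s_\delta\,\ell_\kappa^2\,V_\Pi.
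\]
The first term is negligible by Proposition~\ref{prop:typeI}, since $p(\om_1)\Pi_1=\Pi_1E(\om_1)$. The others are negligible by Proposition~\ref{prop:typeII}.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{thm:main}]
The statement on the density was proved in Section~\ref{sec:measure}. Let $\ep>0$. By Corollary~\ref{cor:frozen} and Proposition~\ref{prop:final}, every $x_0\in U$ is the centre of a ball such that
\[
|\mathcal D(\zeta^3)|\le\ep\int\zeta^3\,\ud\mm
\]
for all smooth $\zeta\ge0$ compactly supported in that ball.

Let $\phi\in C_c^\infty(U)$ be real with $|\phi|\le1$. Cover its support by finitely many of these balls. Choose smooth $\zeta_i\ge0$, compactly supported in them, with $\sum\zeta_i^3\le1$ and with equality on $\operatorname{supp}\phi$. Then
\[
\phi=\sum_i\Big(\big((\phi+2)^{1/3}\zeta_i\big)^3-\big(2^{1/3}\zeta_i\big)^3\Big),
\]
so $|\mathcal D(\phi)|\le5\ep\,\mm(\R^d)$. Since $\ep$ is arbitrary, $\mathcal D(\phi)=0$. This proves (V3).
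\end{proof}

\section{Relation with null dust}\label{sec:dust}

With only two directions of propagation, the transport equations follow from the Bianchi identity. This is why Theorem~\ref{thm:dust} needs the exponent $3$ only for the limit.

\begin{proof}[Proof of Theorem~\ref{thm:dust}]
\pfstep{Step~1: The support of $\mu$} By \eqref{eq:H} and the strong convergence of $\rd_{\theta^A}g_n$, the components $\xi_A$ vanish on $\operatorname{supp}\mu$. There $p=2g^{u\ub}\xi_u\xi_{\ub}$. Moreover $g^{u\ub}\ne0$, because independent null covectors are not orthogonal. By (V1), $\mu$ is carried by the directions $\pm\ud u$ and $\pm\ud\ub$. Let $\nu$ and $\nub$ be the projections of these two parts. Then (V2) is \eqref{eq:dust1}.

\pfstep{Step~2: Mollification} Put $m=g^{-1}$, $m_\ep=\mathcal J_\ep m$ and $g_\ep=m_\ep^{-1}$. We claim that
\begin{equation}\label{eq:moll}
\Ric(g_\ep)-\mathcal J_\ep\Ric(g)\to0\quad\text{in }L^{3/2}_{loc}.
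\end{equation}
Schematically, $\Ric(g)=\rd(F(m)\rd m)+F_1(m)\rd m\,\rd m$ with $F,F_1$ smooth. The quadratic terms converge in $L^{3/2}_{loc}$. The other terms contribute
\[
\rd\big((F(m_\ep)-F(m))\rd m_\ep\big)+\rd\big([F(m),\mathcal J_\ep]\rd m\big).
\]
The second expression tends to zero by (F3). The first does too, since locally $F(m_\ep)\to F(m)$ in $W^{1,3}$, $\|m_\ep-m\|_3=O(\ep)$ and $\|\rd^2m_\ep\|_3=o(\ep^{-1})$.

\pfstep{Step~3: The Bianchi identity} For $X=\varphi\,\rd_u$ we have
\[
\int G(g_\ep)_{\alpha\beta}(\mathcal L_Xm_\ep)^{\alpha\beta}\,\mathrm{dVol}_{g_\ep}=0.
\]
Since $\mathcal L_Xm_\ep$ is bounded in $L^3$, \eqref{eq:moll} lets us replace $\Ric(g_\ep)$ by $\mathcal J_\ep\Ric(g)$ here, with an error $o(1)$. By \eqref{eq:dust1}, this tensor has only $uu$ and $\ub\ub$ components. As $m_\ep^{uu}=m_\ep^{\ub\ub}=0$, it is trace-free for $g_\ep$, and
\[
(\mathcal L_Xm_\ep)^{uu}=-2m_\ep^{u\alpha}\rd_\alpha\varphi,\qquad(\mathcal L_Xm_\ep)^{\ub\ub}=0.
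\]
Now $m_\ep\to g^{-1}$ locally uniformly, and $\sqrt{|g_\ep|}\,\mathcal J_\ep\Ric(g)_{uu}\rightharpoonup\nu$ as measures. Letting $\ep\to0$ gives the first equation in \eqref{eq:dust2}. Taking $X=\varphi\,\rd_{\ub}$ gives the second.
\end{proof}

\end{document}
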